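# The Chern–Weil formula and the Bogomolov–Gieseker equality on normal Kähler varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guenancia and Păun proved the Bogomolov–Gieseker inequality, with its equality case, for stable reflexive sheaves on compact Kähler varieties with quotient singularities in codimension two. We remove the hypothesis on the singularities. On every normal compact Kähler variety we construct a second Chern class of reflexive sheaves whose discriminant extends both the orbifold discriminant and Langer's discriminant for projective varieties. We prove that this class is represented by the Chern–Weil form of the singular Hermite–Einstein metric.

## 1. Introduction

Throughout, $(X,\omega)$ is an irreducible normal compact Kähler space of dimension $n\ge2$, and $\mathcal F$ is a reflexive sheaf of rank $r$. We write $\Delta=2rc_2-(r-1)c_1^2$. For a Hermitian metric $h$, let $\Theta_h$ be $i$ times its Chern curvature and $\Theta_h^0$ the trace-free part. A bundle is *projectively unitary flat* if it has a metric with $\Theta_h^0=0$.

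### Previous results

1. Suppose $X$ has quotient singularities in codimension two and $\mathcal F$ is stable. Then the orbifold discriminant satisfies $\Delta(\mathcal F)\cdot\omega^{n-2}\ge0$, with equality if and only if $\mathcal F|_{X_{\rm reg}}$ is locally free and projectively unitary flat. This is the main theorem of Guenancia–Păun [GP]. The inequality is due to Ou [Ou], using [KO]. For equality on klt spaces see also Fu–Ou [FO]. There are versions for Higgs sheaves [ZZZ] and for nef and big classes [Sem], again with orbifold Chern classes.

2. For arbitrary normal $X$, stable sheaves have singular Hermite–Einstein metrics, by Chen [Ch] and Cao–Graf–Naumann–Păun–Peternell–Wu [C+]. Chen showed that the energy of this metric is *at most* the discriminant of any extension of $\mathcal F$ to a Kähler resolution. Energy can be lost, so this gives only a sufficient condition for projective flatness. Chen asks, already for surfaces, when a Chern–Weil formula holds, and expects a connection with the classes of Wahl and Langer.

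3. For arbitrary normal *projective* $X$, Langer [La], building on Wahl [Wa], defined $\Delta(\mathcal F)$ as a multilinear form on $\operatorname{Pic}X$ and proved Bogomolov's inequality for it.

### New results

A *model* of $\mathcal F$ is a vector bundle $V$ on an orbifold resolution $\pi:Y\to X$ that agrees with $\mathcal F$ off the exceptional divisor. Isotropy along that divisor is allowed (Definition 2.1).

**Theorem A.** *There is a unique class $\widehat{\rm ch}_2(\mathcal F)\in H_{2n-4}(X,\mathbb R)$ with the following property. For every Kähler form $\omega$, the supremum of ${\rm ch}_2(V)\cdot\omega^{n-2}$ over all models is finite, and $\pi_*({\rm ch}_2(V)\cap[Y])\to\widehat{\rm ch}_2(\mathcal F)$ along every maximizing sequence. Put*
$$\hat c_1^2(\mathcal F)=2\,\widehat{\rm ch}_2(\det\mathcal F),\qquad \hat c_2=\tfrac12\hat c_1^2-\widehat{\rm ch}_2,\qquad \hat\Delta=2r\hat c_2-(r-1)\hat c_1^2 .$$

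1. *We have $\hat\Delta(\mathcal F)\cdot\omega^{n-2}=\inf_V\Delta(V)\cdot\omega^{n-2}$, the infimum being over all models.*
2. *If $X$ has quotient singularities in codimension two, these classes are the orbifold Chern classes.*
3. *If $X$ is projective, $\hat\Delta(\mathcal F)$ induces Langer's discriminant on $\operatorname{Pic}X$.*

The Hermite–Einstein metrics of [C+] have polynomial growth near the singularities. We call such metrics *moderate* (§2.3).

**Theorem B.** *Let $\mathcal F$ be $\omega$-polystable, with moderate Hermite–Einstein metric $h$. Then $c_1(h)^2$ and $c_2(h)$ are integrable, define closed currents on $X$, and represent $\hat c_1^2(\mathcal F)$ and $\hat c_2(\mathcal F)$. In particular*
$$\hat\Delta(\mathcal F)\cdot\omega^{n-2}=\frac{r}{4\pi^2n(n-1)}\int_X|\Theta_h^0|^2\,\omega^n .$$

**Theorem C.** *Let $X$ be any normal compact Kähler variety.*

1. *If $\mathcal F$ is $\omega$-polystable, then $\hat\Delta(\mathcal F)\cdot\omega^{n-2}\ge0$. Equality holds if and only if $\mathcal F|_{X_{\rm reg}}$ is locally free and projectively unitary flat.*
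2. *The inequality also holds if $\mathcal F$ is semistable. Equality then implies that the reflexive hulls of the Jordan–Hölder factors are locally free and projectively unitary flat on $X_{\rm reg}$.*
3. *Let $\alpha$ be a class such that $\alpha+t\{\omega\}$ is Kähler for all $t>0$ and $\alpha^n>0$. If $\mathcal F$ is $\alpha$-semistable, then $\hat\Delta(\mathcal F)\cdot\alpha^{n-2}\ge0$.*

**Corollary D.** *Up to isomorphism, irreducible unitary representations of $\pi_1(X_{\rm reg})$ correspond bijectively to stable reflexive sheaves with $c_1\cdot\omega^{n-1}=\widehat{\rm ch}_2\cdot\omega^{n-2}=0$.*

By Theorem A(2), Theorem C(1) contains the main theorem of [GP]. By Theorem A(3), it also extends Langer's inequality for a single polarization to Kähler varieties and determines its equality case. Theorem B supplies the Chern–Weil formula that Chen asked about. To my knowledge, Theorem B and the equality criterion are new already for projective surfaces with non-quotient singularities. Higgs fields and mixed polarizations are not treated here.

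### Method

That the energy is at most $\Delta(V)\cdot\omega^{n-2}$ for every model follows from a degeneration argument in the tradition of [BS, Ch, FO] (§6). The main point is the opposite inequality, which has two ingredients.

In §3 we show that a model which is almost flat along the exceptional curves almost maximizes the Chern–Weil integral of ${\rm ch}_2$, even among singular metrics. We use a *convex* cut-off, which gives the quadratic part of the Bott–Chern form a favourable sign.

In §4 we construct such models by elementary modifications on root orbifolds. Improving an extension by elementary modifications is an idea of Langton [Lt] and Chen–Sun [CS]. Langer [La, §1] combines it with ramified covers for surface singularities.

## 2. Preliminaries

### 2.1. Conventions

We write $dd^c=i\partial\bar\partial$, $\Lambda$ for the trace with respect to $\omega$, and $\Box=\Lambda dd^c$. The slope is $\mu=c_1\cdot\omega^{n-1}/r$. We have ${\rm ch}_2(h)=\operatorname{tr}(\Theta_h^2)/8\pi^2$ and $\Delta=c_1^2-2r\,{\rm ch}_2=-{\rm ch}_2(\operatorname{End})$. Pointwise,
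$$8\pi^2n(n-1)\,{\rm ch}_2(h)\wedge\omega^{n-2}=\big(|\Lambda\Theta_h|^2-|\Theta_h|^2\big)\,\omega^n. \tag{2.1}$$
We abbreviate
$$e(h)=\int{\rm ch}_2(h)\wedge\omega^{n-2},\qquad e(V)={\rm ch}_2(V)\cdot\omega^{n-2}.$$

Smooth forms on $X$ are locally restrictions of smooth forms under embeddings in $\mathbb C^m$. We omit pull-backs from the notation. Every class in $H^{2n-4}(X,\mathbb R)$ is represented by a closed smooth form, compatibly with pull-back, by the Čech–de Rham construction (see [GP, §5.1]).

### 2.2. Models

Orbifolds are effective, and may have isotropy in codimension one. Bundles, forms and divisors on them are understood in the orbifold sense. Principalization of ideals is functorial for local isomorphisms [Wł], so it applies to orbifolds.

The letter $\Sigma$ always denotes a closed analytic subset of $X$ of codimension at least two, outside which $X$ is smooth and $\mathcal F$ is locally free.

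**Definition 2.1.** A *model* $(Y,V)$ consists of a compact connected complex orbifold $Y$, a holomorphic map $\pi:Y\to X$ and a vector bundle $V$ on $Y$ such that, for some $\Sigma$:

- $D=\pi^{-1}(\Sigma)=\bigcup D_i$ is a simple normal crossing divisor, and $\pi:Y\setminus D\to X\setminus\Sigma$ is an isomorphism;
- there is an effective divisor $A$ with support $D$ such that $-A$ is $\pi$-ample on the underlying space of $Y$;
- $V$ is identified with $\mathcal F$ over $Y\setminus D$.

Smooth models exist by the theorems of Hironaka and Rossi. We can enlarge $\Sigma$ by blowing up $Y$ and pulling back $V$. This does not change $e(V)$.

For small $c>0$ the class $\{\omega\}-cA$ is Kähler on the underlying space, so it contains an orbifold Kähler form $\theta$ (see [GP, §2]). Hence there is a function $\phi\le-1$ on $Y\setminus D$ with
$$\omega+dd^c\phi=\theta,\qquad \phi=\sum b_i\log|z_i|^2+\text{smooth},\quad b_i>0,$$
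in orbifold charts where $D_i=\{z_i=0\}$.

Since $\dim\pi(D_i)\le n-2$, the form $\omega^{n-1}$ restricts to zero on $D_i$. We call $D_i$ *essential* if $\dim\pi(D_i)=n-2$.

Let $m_i$ be the order of the generic isotropy along $D_i$. At a general point, $t_i=z_i^{m_i}$ is an equation of $D_i$ in the underlying space. A function $u$ has *growth at most $\nu$ along $D_i$* if
$$u\le\nu\,\big|\log|t_i|^2\big|+O(1)$$
near general points of $D_i$. The symbol $\int_{D_i}$ means integration over the underlying variety, which is $m_i$ times the orbifold integral. For a smooth metric $k$ on $V$, put
$$\delta_i(k)=\int_{D_i}|\Theta_k\wedge\omega^{n-2}| .$$
This vanishes unless $D_i$ is essential.

### 2.3. Moderate metrics

Let $\ell_\Sigma$ be a positive function on $X\setminus\Sigma$ that is, locally on $X$, comparable to $1+\big|\log\sum|f_j|^2\big|$, where the $f_j$ generate the ideal of $\Sigma$. On a model, $\ell_\Sigma$ is comparable to $|\phi|$.

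A smooth metric $h$ on $\mathcal F|_{X\setminus\Sigma}$ is *moderate* if every local section $\sigma$ of $\mathcal F$ or $\mathcal F^*$ satisfies $\log|\sigma|_h\le C\ell_\Sigma$ locally on $X$. For metrics $k$ and $h=ke^s$, put ${\rm dist}(k,h)=|s|=(\operatorname{tr}s^2)^{1/2}$. This pointwise distance satisfies the triangle inequality.

**Lemma 2.2.** *Smooth metrics on models, and flat metrics on $\mathcal F|_{X\setminus\Sigma}$, are moderate. A morphism $u$ between reflexive sheaves with moderate metrics satisfies $\log|u|\le C\ell_\Sigma$.*

*Proof.* For a model, $\pi_*V\subset\mathcal F$ is coherent with quotient supported on $\Sigma$. So $f_j^m\sigma$ is a section of $V$ for large $m$. The same holds for the dual.

For a flat metric, $|\sigma|^2$ is plurisubharmonic off $\Sigma$. It is therefore locally bounded on the normal space $X$ [GR].

Finally, $\mathcal F^*\otimes\mathcal F'\to\mathcal Hom(\mathcal F,\mathcal F')$ is onto off $\Sigma$. So locally $f_j^mu$ is a finite sum of tensor products of sections. ∎

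Applying the last statement to the identity, we see that a metric is moderate exactly when it is at distance $O(\ell_\Sigma)$ from a model metric. Thus tensor operations preserve moderation.

We use three known results.

- **(K1)** A stable reflexive sheaf has a Hermite–Einstein metric, $\Lambda\Theta_h=\lambda\,{\rm Id}$, on $X\setminus\Sigma$, at distance $O(\ell_\Sigma)$ from a smooth metric on $\pi^*\mathcal F/{\rm torsion}$ [C+, Theorem 1.2]. This metric is therefore moderate.
- **(K2)** If $\mathcal F$ is stable, there is $\eta>0$ such that $\mu(\mathcal G)\le\mu(\mathcal F)-\eta$ for all subsheaves with $0<\operatorname{rk}\mathcal G<r$ ([To]; see [Ou, §3]).
- **(K3)** A stable bundle on a compact Kähler orbifold has a Hermite–Einstein metric [ES, Fa].

We also use two standard formulas [Si, §3]. If $g'=gH$ and $\Lambda\Theta_{g'}=\lambda'{\rm Id}$, then
$$\Box\operatorname{tr}H=\operatorname{tr}\big(H(\Lambda\Theta_g-\lambda')\big)+|H^{-1/2}\partial_gH|^2, \tag{2.2}$$
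$$\Box\log\operatorname{tr}H\ge-|\Lambda\Theta_g-\lambda'|. \tag{2.3}$$

### 2.4. A convex cut-off

Fix a model. For $t\le0$ put $\chi(t)=\max(1+t,0)^3$, and let $\chi_R=\chi(\phi/R)$. These $C^2$ functions have compact support in $Y\setminus D$ and increase to $1$ as $R\to\infty$. We have
$$dd^c\chi_R=T_R-\frac{\chi'}R\,\omega,\qquad T_R:=\frac{\chi'}R\,\theta+\frac{\chi''}{R^2}\,i\partial\phi\wedge\bar\partial\phi\ \ge\ \tfrac23\, i\partial\chi_R\wedge\bar\partial\chi_R\ge0, \tag{2.4}$$
where $\chi',\chi''$ are evaluated at $\phi/R$.

**Lemma 2.3.** *Let $\gamma$ be a smooth $(n-1,n-1)$-form on $Y$ with values in a Hermitian bundle, and let $u\ge0$ be measurable.*

(a) *If $\gamma$ restricts to zero on each $D_i$ and $u\le C\phi^2$, then $\int u\,|dd^c\chi_R\wedge\gamma|\to0$.*

(b) *If $u\le C|\phi|$ and $u$ has growth at most $\nu_i$ along $D_i$, then*
$$\limsup_{R\to\infty}\int u\,|dd^c\chi_R\wedge\gamma|\le2\pi\sum_i\nu_i\int_{D_i}|\gamma| .$$

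*Proof.* In a chart, let $\gamma_i$ be the restriction of $\gamma$ to $\{z_i=0\}$. Then $dz_i\wedge d\bar z_i\wedge(\gamma-\gamma_i)=O(|z_i|)$. Hence
$$|dd^c\chi_R\wedge\gamma|\le\frac CR\,\frac{dV}{\prod_j|z_j|}+\sum_i\frac{b_i^2}{R^2}\,\chi''\,\frac{i\,dz_i\wedge d\bar z_i}{|z_i|^2}\wedge|\gamma_i| .$$
The first term contributes $O(1/R)$. This proves (a).

For (b), integrate the $i$-th term first in $z_i$. With $x=-\log|z_i|^2$, the inner integral is
$$\frac{b_i^2}{R^2}\iint u\,\chi''(\phi/R)\,dx\,d(\arg z_i).$$
It is uniformly bounded, since $u$ and $x$ are $O(R)$ on the support. For almost all values of the other coordinates, $\phi=-b_ix+O(1)$ and $u\le m_i\nu_ix+O(1)$. The mass then concentrates at $z_i=0$, and its upper limit is at most
$$2\pi m_i\nu_i\int_{-1}^0|t|\chi''(t)\,dt=2\pi m_i\nu_i .$$
Conclude by Fatou's lemma and a partition of unity. The factor $m_i$ converts the orbifold integral into $\int_{D_i}$. ∎

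**Lemma 2.4.**

(a) *A subharmonic function $u\le C\ell_\Sigma$ on $X\setminus\Sigma$ is constant.*

(b) *A moderate Hermite–Einstein metric has constant $\lambda=2\pi n\,\mu(\mathcal F)/\int\omega^n$.*

(c) *Two moderate Hermite–Einstein metrics on $\mathcal F$ have the same Chern connection.*

*Proof.* (a) Let $v=\max(u,c)$ with $c\in\mathbb R$. By Lemma 2.3(a),
$$\int\chi_R\,dd^cv\wedge\omega^{n-1}=\int v\,dd^c\chi_R\wedge\omega^{n-1}\to0,$$
so $v$ is harmonic. If $u<c$ somewhere, then $v$ attains its minimum, so $u\le c$ everywhere. As $c$ is arbitrary, $u$ is constant.

(b) Write $h=ke^s$ with $k$ a model metric. Integrate $\operatorname{tr}\Theta_h=\operatorname{tr}\Theta_k-dd^c\operatorname{tr}s$ against $\chi_R\,\omega^{n-1}$ and use Lemma 2.3(a).

(c) Write $h'=hH$. By (b), (2.3) and (a), $\operatorname{tr}H$ is constant. By (2.2), $H$ is parallel. ∎

## 3. The comparison inequality

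Call a metric *tame* if it is a smooth metric on some model, or a moderate Hermite–Einstein metric with $L^2$ curvature. For a tame $h$, the form ${\rm ch}_2(h)\wedge\psi$ is integrable for every smooth $\psi$ on $X$. Also $\ell_\Sigma|\Theta_h\wedge\omega^{n-1}|$ is integrable for every $\Sigma$.

**Proposition 3.1.** *Let $k$ be a smooth metric on a model $(Y,V)$ and let $h$ be tame. Suppose ${\rm dist}(k,h)$ has growth at most $\nu_i$ along each essential $D_i$, and put $\varepsilon=\sum\nu_i\delta_i(k)$. Then*
$$e(h)\le e(k)+\varepsilon. \tag{3.1}$$
*Moreover, for every closed smooth real $(2n-4)$-form $\psi$ on $X$,*
$$\Big|\int\big({\rm ch}_2(k)-{\rm ch}_2(h)\big)\wedge\psi\Big|\le C_\psi\,\big(e(k)-e(h)+\varepsilon\big), \tag{3.2}$$
*where $C_\psi$ depends only on $\psi$ and $\omega$.*

*Proof.* After blowing up $Y$ we may assume that $h$ is smooth on $Y\setminus D$. The new divisors are contracted in the old $Y$, so $\Theta_k\wedge\omega^{n-2}$ vanishes on them and $\varepsilon$ is unchanged. Write $h=ke^s$. Then $|s|\le C|\phi|$.

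**Step 1: the Bott–Chern form** (Donaldson [Do]). Let $h_t=ke^{ts}$, with curvature $\Theta_t$ and $(1,0)$-connection $\partial_t$. Since $s$ is $h_t$-self-adjoint, the $(1,1)$-form $q_t=i\operatorname{tr}(\partial_ts\wedge\bar\partial s)$ is semipositive. From $\frac d{dt}\Theta_t=i\bar\partial\partial_ts$ and the Bianchi identity we get
$$\frac d{dt}\operatorname{tr}\Theta_t^2=-2\,dd^c\operatorname{tr}(s\Theta_t),\qquad \frac d{dt}\operatorname{tr}(s\Theta_t)=q_t-\tfrac12dd^c|s|^2 .$$
Put
$$\beta=\operatorname{tr}(s\Theta_k),\qquad P=\int_0^1(1-t)q_t\,dt,\qquad Q=\int_0^1q_t\,dt .$$
Then $0\le P\le Q$, and on $Y\setminus D$
$$4\pi^2\big({\rm ch}_2(k)-{\rm ch}_2(h)\big)=dd^c(\beta+P), \tag{3.3}$$
$$Q=\tfrac12dd^c|s|^2+\operatorname{tr}(s\Theta_h)-\operatorname{tr}(s\Theta_k). \tag{3.4}$$
Integrate (3.4) against $\chi_R\,\omega^{n-1}$. The first term tends to zero by Lemma 2.3(a), and the other two stay bounded. Hence
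$$\int P\wedge\omega^{n-1}<\infty. \tag{3.5}$$

**Step 2: proof of (3.1).** Integrate (3.3) against $\chi_R\,\omega^{n-2}$. By (2.4) and (3.5),
$$4\pi^2\big(e(k)-e(h)\big)=M_R+\int dd^c\chi_R\wedge\beta\wedge\omega^{n-2}+o(1),$$
where $M_R=\int T_R\wedge P\wedge\omega^{n-2}\ge0$. Apply Lemma 2.3(b) with $u=|s|$ and $\gamma=\Theta_k\wedge\omega^{n-2}$. It bounds the absolute value of the last integral by $2\pi\varepsilon+o(1)$. Therefore
$$0\le\limsup M_R\le4\pi^2\big(e(k)-e(h)\big)+2\pi\varepsilon, \tag{3.6}$$
which implies (3.1).

**Step 3: proof of (3.2).** Only the $(n-2,n-2)$-part $\psi_0$ of $\psi$ matters, and $d\psi=0$ gives $dd^c\psi_0=0$. Using local embeddings of $X$, choose $C_\psi$ such that $|\psi_0|\le C_\psi\,\omega^{n-2}$ on every complex $(n-2)$-plane in the ambient tangent spaces. Then
$$|T_R\wedge P\wedge\psi_0|\le C_\psi\,T_R\wedge P\wedge\omega^{n-2}.$$
Since $\pi|_{D_i}$ has rank at most $n-2$, we also have $|\Theta_k\wedge\psi_0|\le C_\psi|\Theta_k\wedge\omega^{n-2}|$ on $D_i$. As in Step 2,
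$$\limsup\Big|\int dd^c\chi_R\wedge\psi_0\wedge(\beta+P)\Big|\le C_\psi\big(\limsup M_R+2\pi\varepsilon\big). \tag{3.7}$$

When (3.3) is integrated against $\chi_R\psi_0$, the only other terms are $\int i\partial\chi_R\wedge\bar\partial\psi_0\wedge(\beta+P)$ and its conjugate. We show that they tend to zero.

The part containing $\beta$ is $O(1/R)$, because $|\phi|\,|d\phi|$ is integrable on $Y$. For the other part, diagonalizing $P$ with respect to $\omega$ gives the pointwise bound
$$|\partial\chi_R\wedge\bar\partial\psi_0\wedge P|\le C\,\big(i\partial\chi_R\wedge\bar\partial\chi_R\wedge P\wedge\omega^{n-2}\big)^{1/2}\big(P\wedge\omega^{n-1}\big)^{1/2}.$$
Over a compact set $K\subset Y\setminus D$ the integral is $O(1/R)$. By (2.4), over the complement of $K$ it is at most
$$C\,M_R^{1/2}\Big(\int_{Y\setminus K}P\wedge\omega^{n-1}\Big)^{1/2}.$$
By (3.5) and (3.6) this is uniformly small when $K$ is large. So these terms tend to zero, and (3.2) follows from (3.6) and (3.7). ∎

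**Remark 3.2.** Steps 1 and 2 use $\omega$ and $\theta$ only as closed semipositive forms with $\omega^{n-1}|_{D_i}=0$. So (3.1) also holds on a compact manifold $Z'$, generically finite over $Y$, on which the preimage of $D$ has simple normal crossings. Here $\omega,\phi,k$ are pulled back. The metric $h$ is smooth on a second bundle on $Z'$, identified with $V$ off the preimage of $D$, and ${\rm dist}(k,h)\le C|\phi|$.

## 4. Almost flat models

Fix a model $(Y_0,V_0)$ with $Y_0$ a manifold, and a smooth metric $k_0$ on $V_0$.

**Proposition 4.1.** *There are a constant $C$ and, for each $N\ge1$, a model $(Y_N,V_N)$ with a smooth metric $k_N$, such that:*

(i) *$Y_N$ maps to $Y_0$, and the map of underlying spaces is an isomorphism over the complement of a subset of $X$ of codimension at least three. In particular the essential divisors are the same.*

(ii) *${\rm dist}(k_0,k_N)$ has growth at most $C$ along each essential divisor.*

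(iii) *$\sum_i\delta_i(k_N)\le C/N$.*

*For finitely many sheaves with models on $Y_0$, the same $Y_N$ can be used for all of them.*

We may assume that there is an essential divisor, since otherwise $(Y_0,V_0,k_0)$ works for every $N$.

### 4.1. Set-up

Let $E_i$ be the exceptional components of $Y_0$, and let $A_0=\sum a_iE_i$ be as in Definition 2.1. For $E_i$ essential, let $E_i\to B_i\to\pi(E_i)$ be the Stein factorization. Give $B_i$ the measure $\omega^{n-2}$, of total mass $v_i>0$. If $n=2$, then $B_i$ is a point of mass one.

A general fibre $C_b$ of $E_i\to B_i$ is a smooth connected curve. It meets only essential components, and meets the $E_j$ with $j\ne i$ transversally at distinct points. Since $A_0\cdot C_b<0$, we have
$$\kappa_i:=-E_i\cdot C_b>0 .$$
As $-A_0$ is $\pi$-ample, we can fix an integer $M>0$ such that $V_0(MA_0)$ and $V_0^*(MA_0)$ have negative curvature on all these curves.

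Let $Y_0^{[N]}$ be the orbifold obtained by taking an $N$-th root of the equation of each $E_i$. Let $\mathcal M_N$ be the set of models $(Y,V)$ with the following two properties.

- $Y\to Y_0^{[N]}$ is a composite of blow-ups whose centres lie over subsets of $\Sigma$ of dimension at most $n-3$.
- At general points of every essential divisor,
$$V_0(-MA_0)\subset V\subset V_0(MA_0). \tag{4.1}$$

This set contains the pull-back of $V_0$. Its members satisfy (i), and they satisfy (ii) for any smooth metric, with $C=\sqrt r\,M\max a_i$. By (3.1), applied with $k=k_0$, the function $e(V)$ is bounded above on $\mathcal M_N$.

Let $D_i\subset Y$ be the divisor over $E_i$, and let $\mathcal C_b\subset D_i$ be its general fibre. This is the curve $C_b$ with orbifold points of order $N$ and an additional generic stabilizer $\mu_N$. We define degrees on $\mathcal C_b$ by integrating $c_1$ over $C_b$. Thus $\deg\mathcal O(D_i)|_{\mathcal C_b}=-\kappa_i/N$.

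### 4.2. Making the slopes small

**Lemma 4.2.** *Let $(Y,V)\in\mathcal M_N$. Suppose that for $b$ in a non-null set $B'\subset B_i$, the maximal destabilizing subbundle $W_b$ of $V|_{\mathcal C_b}$ has rank $p$ and degree $d$. Then some saturated coherent subsheaf $W\subset V|_{D_i}$ restricts to $W_b$ for a non-null set of $b\in B'$.*

*Proof.* Let $G$ be the underlying space of the bundle over $D_i$ of $\mu_N$-invariant $p$-planes in $V$. It is projective over $X$, hence compact Kähler. Rank $p$ subbundles of $V|_{\mathcal C_b}$ correspond to irreducible curves in $G$ of degree one over $C_b$. The degree of the subbundle depends only on the homology class of the curve. Let $\Gamma_b$ correspond to $W_b$.

The Barlet space of curves in $G$ has countably many irreducible components, all compact [Fu]. Choose a compact irreducible analytic subset $T$ of it, of minimal dimension, that contains $\Gamma_b$ for a non-null set of $b\in B'$. By minimality, every dense Zariski open subset $T^\circ\subset T$ has the same property.

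All members of $T$ are homologous. They have $\omega$-degree zero, so they are contracted in $B_i$. We may therefore choose $T^\circ$ so that its members are reduced and irreducible, and have degree one over a general fibre $C_b$. They define subbundles of rank $p$ and degree $d$. For $b\in B'$ the only such subbundle is $W_b$. So the dominant meromorphic map $T\dashrightarrow B_i$ is generically one-to-one.

The curves of $T^\circ$ thus sweep out a subset of $G$ whose closure is analytic and bimeromorphic to $D_i$. This is a meromorphic section of the Grassmann bundle, and it defines $W$. ∎

Now choose $(Y,V)\in\mathcal M_N$ with
$$e(V)>\sup_{\mathcal M_N}e-\min_i\frac{v_i\kappa_i}{2N^2}. \tag{4.2}$$

**Lemma 4.3.** *For each essential $D_i$ and almost every $b\in B_i$, the Harder–Narasimhan slopes of $V|_{\mathcal C_b}$ lie in $[-\kappa_i/N,\kappa_i/N]$.*

*Proof.* Conditions (4.1) and (4.2) are invariant under duality, so it suffices to prove the upper bound. Suppose it fails. There are only countably many pairs $(p,d)$, so Lemma 4.2 gives $W\subset V|_{D_i}$ of rank $p$ and fibre degree $d>p\kappa_i/N$. Its restriction to $\mathcal C_b$ is semistable for a non-null set of $b$.

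The torsion-free quotient $V|_{D_i}/W$ is locally free off a set of dimension at most $n-3$. Principalize the preimage in $\mathcal O_Y$ of its first nonzero Fitting ideal. On the strict transform of $D_i$, the quotient becomes locally free modulo torsion. This keeps us in $\mathcal M_N$ and does not change $e(V)$. So we may assume that $W$ is a subbundle.

Define a vector bundle $V\subset V^+\subset V(D_i)$ by $V^+/V=W(D_i)$. We claim that $V^+\in\mathcal M_N$. The left inclusion in (4.1) is clear. By (4.1) and Hartogs' theorem, there is a morphism $V\to V_0(MA_0)$ near a general $\mathcal C_b$. It vanishes on $W|_{\mathcal C_b}$ whenever this bundle is semistable, because $W|_{\mathcal C_b}$ has positive slope and the target has no subsheaf of positive degree. So it vanishes on $W$ generically. This says that $V^+\subset V_0(MA_0)$ at general points of $D_i$, and proves the claim.

Near $D_i$ the inclusion $V\to V^+$ is smoothly isomorphic to $\widetilde W\oplus\widetilde Q\to\widetilde W(D_i)\oplus\widetilde Q$, with $\widetilde W$ extending $W$. To see this, patch local holomorphic projections onto extensions of $W$ by a partition of unity, and take the spectral decomposition of the resulting endomorphism of $V$ and $V^+$. Hence
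$${\rm ch}(V^+)-{\rm ch}(V)={\rm ch}(\widetilde W)(e^\tau-1),$$
where $\tau$ is the Thom class of $D_i$. It follows that
$$e(V^+)-e(V)=\frac1N\int_{D_i}\Big(c_1(W)+\frac p2\,c_1(\mathcal O(D_i))\Big)\wedge\omega^{n-2}=\frac{v_i}N\Big(d-\frac{p\kappa_i}{2N}\Big)>\frac{v_i\kappa_i}{2N^2}.$$
This contradicts (4.2). ∎

### 4.3. Making the curvature small

Let $k$ be any smooth metric on $V$, and fix an essential $D_i$. We modify $k$, leaving it unchanged near the other components of $D$, so that $\delta_i\le C/N$. Doing this for each $i$ in turn gives (iii).

Put $I_b(k)=\int_{C_b}|\Theta_k|$, so that $\delta_i(k)=\int_{B_i}I_b(k)\,\omega^{n-2}$. Put $c_N=(2\pi\sqrt r\,\kappa_i+1)/N$.

*One fibre.* Let $b$ be as in Lemma 4.3. Filter $V|_{\mathcal C_b}$ with stable quotients, of slopes $\mu_j\in[-\kappa_i/N,\kappa_i/N]$. The generic stabilizer acts on each quotient by a single character. After a twist by a power of $\mathcal O(D_i)$, the quotient is therefore a bundle on an effective orbifold curve. By (K3), it has a metric of curvature $2\pi\mu_j\,a\cdot{\rm Id}$, where $a$ is a fixed area form of mass one.

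Split the filtration smoothly and rescale the summands so that the second fundamental forms tend to zero. This gives a metric $ke^u$ on $V|_{\mathcal C_b}$ with $I_b<c_N$.

*Matching at the crossings.* Near each point of $\mathcal C_b\cap D_j$, $j\neq i$, take an orbifold coordinate $w$. Replace $u$ by $\rho u$, where $\rho=\rho_0(\log|w|^2/S)$, with $\rho_0=0$ on $(-\infty,-2]$ and $\rho_0=1$ on $[-1,\infty)$. On the shrinking disc where the metric changes, its curvature is $O(1+|d\rho|^2+|dd^c\rho|)$. The integral of this is $O(1/S)$. For large $S$ we still have $I_b<c_N$.

Extend the result to a metric $k^b$ on $V$ that equals $k$ near $\bigcup_{j\ne i}D_j$. By continuity, $I_{b'}(k^b)<c_N$ for $b'$ in a neighbourhood $U_b$ of $b$. We take $U_b$ relatively compact in the locus of general fibres.

*Patching.* The sets $U_b$ cover almost all of $B_i$. Choose finitely many disjoint compact sets $K_l\subset U_{b_l}$ such that
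$$\int_{B_i\setminus\bigcup K_l}I_b(k)\,\omega^{n-2}<\frac1N .$$
Choose smooth functions $0\le\rho_l\le1$ on $Y$ with disjoint supports. We require that on $D_i$ the function $\rho_l$ is pulled back from $B_i$, equals $1$ over $K_l$, and is supported over a small neighbourhood $K_l'\subset U_{b_l}$ of $K_l$. Set
$$k'=k+\sum_l\rho_l\,(k^{b_l}-k).$$
The $\rho_l$ are constant on the fibres. So $I_b(k')$ is bounded on $K_l'$ independently of their choice. If the sets $K_l'\setminus K_l$ have small enough measure, then $\delta_i(k')\le c_Nv_i+2/N$.

This proves Proposition 4.1 for one sheaf. For a further sheaf, repeat the argument with the orbifold already constructed in place of $Y_0^{[N]}$. Pulling back the earlier bundles and metrics preserves (i)–(iii). ∎

## 5. Proof of Theorem A

### Construction of the class

Call a sequence $(V_N,k_N)$ *almost flat* if it satisfies (i)–(iii) of Proposition 4.1. Fix one.

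Let $h$ be tame. Since ${\rm dist}(k_0,h)=O(\ell_{\Sigma'})$ for some $\Sigma'$, property (ii) shows that the growth of ${\rm dist}(k_N,h)$ along the essential divisors is bounded independently of $N$. By (iii), Proposition 3.1 applies to $k_N$ and $h$ with $\varepsilon\le C_h/N$. Thus
$$e(h)\le e(k_N)+C_h/N .$$
The $k_N$ are themselves tame, and $e(k_N)$ is bounded above by (3.1) with $k=k_0$. Consequently
$$\hat e:=\lim_Ne(k_N)=\sup_{\rm models}e(V)=\sup_{h\ \rm tame}e(h)<\infty . \tag{5.1}$$

For closed $\psi$, inequality (3.2) gives
$$\limsup_N\Big|\int\big({\rm ch}_2(k_N)-{\rm ch}_2(h)\big)\wedge\psi\Big|\le C_\psi\big(\hat e-e(h)\big).$$
Taking $h=k_{N'}$ with $N'$ large shows that $\int{\rm ch}_2(k_N)\wedge\psi$ is a Cauchy sequence. Its limit vanishes if $\psi$ is exact. So the classes $\pi_*({\rm ch}_2(V_N)\cap[Y_N])$ converge. Call the limit $\widehat{\rm ch}_2(\mathcal F)$. For every tame $h$ and closed $\psi$,
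$$\Big|\widehat{\rm ch}_2(\mathcal F)\cdot\psi-\int{\rm ch}_2(h)\wedge\psi\Big|\le C_\psi\big(\hat e-e(h)\big). \tag{5.2}$$
In particular every maximizing sequence of models has the same limit.

Replacing $\omega$ by another Kähler form changes each $\delta_i$ by at most a bounded factor. So the same sequence is almost flat for every Kähler form, and the class does not depend on $\omega$.

Determinants, endomorphism bundles and direct sums of almost flat sequences on the same $Y_N$ are almost flat. Hence $\widehat{\rm ch}_2$ is additive on direct sums, and
$$\hat\Delta(\mathcal F)=\lim_N\pi_*\big(\Delta(V_N)\cap[Y_N]\big)=-\widehat{\rm ch}_2(\mathcal End\,\mathcal F). \tag{5.3}$$

**Proof of (1).** If $V$ is a model of $\mathcal F$, then $\operatorname{End}V$ is a model of $\mathcal End\,\mathcal F$. Apply (5.1) to $\mathcal End\,\mathcal F$ and use (5.3).

**Proof of (2).** We use the orbifold modification of [KO] and [Ou, §2] (see also [GP, §5.3]). It gives a compact orbifold $\widehat X\to X$ and a bundle $\widehat V$ which, outside a subset of $X$ of codimension at least three, are the standard orbifold structure of $X$ and the orbibundle of $\mathcal F$. The orbifold Chern classes of $\mathcal F$ are the direct images of those of $\widehat V$.

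Choose a smooth model $Y_0$ dominating the underlying space of $\widehat X$. It is the blow-up of the ideal $\pi_*\mathcal O(-mA_0)$ for large $m$. Principalize this ideal on $\widehat X$, obtaining $g:Y\to\widehat X$. Then $Y$ dominates $Y_0$, and $(Y,g^*\widehat V)$ is a model. For $A$ one takes a large multiple of $A_0$ plus a $g$-exceptional divisor.

Let $k$ be the pull-back of a smooth metric on $\widehat V$. Each essential $D_i$ has image of dimension $n-2$ in $\widehat X$, so $\delta_i(k)=0$. By (3.1), $e(k)=\hat e$. By (5.2), ${\rm ch}_2(k)$ represents $\widehat{\rm ch}_2(\mathcal F)$. The same argument applies to $\det\mathcal F$.

**Proof of (3).** Both sides are symmetric and multilinear. So it suffices to evaluate them on $L^{n-2}$ with $L$ ample, and we take $\omega\in c_1(L)$. By [La, Theorem 0.4], Langer's number is
$$\inf\ \frac{\Delta(G)\cdot f^*L^{n-2}}{\deg f}.$$
Here $f:Z\to X$ runs over alterations by smooth projective varieties. The bundle $G$ runs over those whose reflexive direct image on the Stein factorization of $f$ is the reflexive pull-back of $\mathcal F$.

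By Kawamata's covering lemma and resolution of singularities, each $Y_N$ is dominated generically finitely by a smooth projective variety. The pull-back of $V_N$ is allowed in the infimum. By (5.3), Langer's number is at most $\hat\Delta(\mathcal F)\cdot L^{n-2}$.

Conversely, fix $(f,G)$ and a smooth metric $k_G$. For some $\Sigma'\supset\Sigma$ we have $G=f^*\mathcal F$ over $X\setminus\Sigma'$. As in Lemma 2.2, ${\rm dist}(k_0,k_G)\le C\ell_{\Sigma'}$. Blow up $Y_N$ to enlarge $\Sigma$ to $\Sigma'$. Choose $Z'$ as in Remark 3.2, dominating both this orbifold and $Z$ over $X$. Apply (3.1) on $Z'$ to $\operatorname{End}k_N$ and $\operatorname{End}k_G$.

A divisor $E\subset Z'$ contributes to $\varepsilon$ only if it dominates an essential $E_i\subset Y_0$. If $m_E$ is its ramification index over $Y_0$, its contribution is at most $C\,m_E\deg(E/E_i)\,\delta_i(k_N)$, with $C$ independent of $N$. For each $i$ we have $\sum_Em_E\deg(E/E_i)=\deg(Z'/X)$. Dividing by this degree gives
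$$\frac{\Delta(G)\cdot f^*L^{n-2}}{\deg f}\ge\Delta(V_N)\cdot L^{n-2}-\frac CN .$$
Let $N\to\infty$. ∎

## 6. Proof of Theorem B

We use the following consequence of the Poincaré–Lelong formula for $\det W\to\bigwedge^{\operatorname{rk}W}V$. On a fixed model there is a constant $C$ such that
$$c_1(W)\cdot\gamma_1\cdots\gamma_{n-1}\le C\,\theta\cdot\gamma_1\cdots\gamma_{n-1} \tag{6.1}$$
for all subsheaves $W\subset V$ and all closed semipositive $(1,1)$-forms $\gamma_j$.

**Proposition 6.1.** *Let $\mathcal F$ be stable, with moderate Hermite–Einstein metric $h$. Then $\Theta_h\in L^2$, and $e(V)\le e(h)$ for every model.*

*Proof.* We may assume that $h$ is smooth on $Y\setminus D$. Put $\omega_t=\omega+t\theta$, with operators $\Lambda_t$ and $\Box_t$.

A subsheaf $W\subset V$ has the same $\omega$-slope as $\pi_*W\subset\mathcal F$. By (K2) and (6.1), $V$ is $\omega_t$-stable for small $t>0$. By (K3) it has a Hermite–Einstein metric $h_t$ for $\omega_t$. The constants $\lambda_t$ tend to the constant $\lambda$ of $h$, by Lemma 2.4(b). Write $h_t=hH_t$.

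**Step 1: a barrier.** The form $\omega$ is degenerate at every point of $D$. So there is a neighbourhood $U\neq Y$ of $D$ on which $\Lambda_t\theta\ge2n$ for all small $t$. On $U\setminus D$,
$$\Box_t\phi=\Lambda_t\theta-\Lambda_t\omega\ge\Lambda_t\theta-n\ge\tfrac12\Lambda_t\theta .$$
Fix a smooth metric $k$ on $V$. By (2.3),
$$\Box_t\log\operatorname{tr}(k^{-1}h_t)\ge-C_1\Lambda_t\theta$$
with $C_1>0$ independent of $t$. Hence $\log\operatorname{tr}(k^{-1}h_t)+3C_1\phi$ is strictly subharmonic on $U\setminus D$. It tends to $-\infty$ along $D$, so it attains its maximum on the compact set $K=Y\setminus U$.

Scale $h_t$ so that $\max_K\operatorname{tr}H_t=1$. Since $h$ is moderate, we obtain
$$\log\operatorname{tr}H_t\le C|\phi|\quad\text{on }Y\setminus D, \tag{6.2}$$
with $C$ independent of $t$.

**Step 2: the limit is scalar.** On compact subsets of $Y\setminus D$ we have $\omega_t\to\omega$ and $\Lambda_t\Theta_h-\lambda_t\to0$ smoothly. By (2.2), (2.3) and (6.2), on each such subset there is $c_0>0$ with
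$$\Box_t\operatorname{tr}H_t\ge c_0|\partial_hH_t|^2-o(1),\qquad \Box_t\log\operatorname{tr}H_t\ge-o(1). \tag{6.3}$$
So $H_t$ is bounded in $W^{1,2}_{\rm loc}$. Along a sequence $t\to0$ it converges, in $L^2_{\rm loc}$ and almost everywhere, to some $H_0\ge0$. The local mean value inequality and $\max_K\operatorname{tr}H_t=1$ show that $H_0\not\equiv0$.

By (6.2) and (6.3), $\log\operatorname{tr}H_0$ is subharmonic and at most $C|\phi|$. By Lemma 2.4(a) it is constant. Testing the first inequality of (6.3) against cut-off functions now gives $\partial_hH_t\to0$ in $L^2_{\rm loc}$. Thus $H_0$ is parallel, hence holomorphic. It extends to an endomorphism of the reflexive sheaf $\mathcal F$. By stability, $H_0=c\,{\rm Id}$ with $c>0$.

**Step 3: convergence of the curvature.** The functions $\log\det H_t$ are locally bounded above and converge almost everywhere to $r\log c$. Also
$$\Box_t\log\det H_t=\operatorname{tr}(\Lambda_t\Theta_h-\lambda_t)\to0$$
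locally uniformly. By Harnack's inequality and interior estimates, $\det H_t\to c^r$ locally uniformly.

The mean value inequality applied to $\operatorname{tr}H_t-rc$ gives $\operatorname{tr}H_t\le rc+o(1)$ locally uniformly. By the equality case of the arithmetic–geometric mean inequality, $H_t\to c\,{\rm Id}$ locally uniformly. Therefore
$$\Theta_{h_t}=\Theta_h+i\bar\partial(H_t^{-1}\partial_hH_t)\to\Theta_h$$
as distributions on $Y\setminus D$. Lower semicontinuity of the $L^2$ norm on compact subsets gives
$$\int|\Theta_h|^2\omega^n\le\liminf\int|\Theta_{h_t}|^2_{h_t,\omega_t}\,\omega_t^n=r\lambda^2\int\omega^n-8\pi^2n(n-1)\,e(V).$$
The equality is (2.1) together with the Chern–Weil formula on $Y$. By (2.1) for $h$, this is the assertion. ∎

*Proof of Theorem B.* Suppose first that $\mathcal F$ is stable. By Proposition 6.1, $h$ is tame and $e(h)\ge\hat e$. By (5.1), $e(h)=\hat e$. Then (5.2) gives
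$$\int{\rm ch}_2(h)\wedge\psi=\widehat{\rm ch}_2(\mathcal F)\cdot\psi$$
for every closed smooth $\psi$. Taking $\psi$ exact shows that the current ${\rm ch}_2(h)$ is closed on $X$.

If $\mathcal F$ is polystable, the direct sum of the metrics (K1) on its summands is Hermite–Einstein by Lemma 2.4(b). It has the same curvature as $h$ by Lemma 2.4(c). The statement for ${\rm ch}_2$ follows by additivity.

Applying the stable case to $(\det\mathcal F,\det h)$ gives the statement for $c_1^2$, and hence for $c_2$. The energy formula is (2.1) for $\operatorname{End}h$, whose mean curvature vanishes and whose curvature has squared norm $2r|\Theta_h^0|^2$. ∎

## 7. Proofs of Theorem C and Corollary D

*Proof of Theorem C(1).* The inequality follows from Theorem B.

Suppose equality holds. Then $\Theta_h^0=0$ on $X\setminus\Sigma$. Let $U\subset X_{\rm reg}$ be a ball. Since $U\setminus\Sigma$ is simply connected, the flat algebra bundle $\mathcal End\,\mathcal F$ has a parallel system of orthogonal matrix units there. These extend over $U$ by reflexivity. Hence $\mathcal F|_U\simeq\mathcal L^{\oplus r}$ with $\mathcal L$ reflexive of rank one, and therefore invertible. Off $\Sigma$, the metric $h$ is the orthogonal sum of $r$ copies of one metric on $\mathcal L$.

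Rescale $h$ conformally so that $\det h$ is smooth on $X_{\rm reg}$. The rescaled metric then extends smoothly to $X_{\rm reg}$ and has $\Theta^0=0$.

Conversely, suppose $\mathcal F|_{X_{\rm reg}}$ is projectively unitary flat. Then $\mathcal End\,\mathcal F$ has a flat metric $g$, which is tame by Lemma 2.2. By (5.1) and (5.3),
$$0=e(g)\le-\hat\Delta(\mathcal F)\cdot\omega^{n-2}.$$
So equality holds. ∎

*Proof of Theorem C(2) and C(3).* Take a filtration of $\mathcal F$ with torsion-free quotients $\mathcal G_j$, of ranks $r_j$ and slopes $\mu_j$. Let $V$ be any model. After enlarging $\Sigma$ and principalizing Fitting ideals, the filtration induces a filtration of $V$ by subbundles. Its quotients $V^j$ are models of the $\mathcal G_j^{**}$. With $\xi_j=c_1(V^j)/r_j-c_1(V)/r$,
$$\frac{\Delta(V)}r=\sum_j\frac{\Delta(V^j)}{r_j}-\sum_jr_j\xi_j^2 .$$
The Hodge index theorem for $\omega+t\theta$ gives, as $t\to0$,
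$$\xi_j^2\cdot\omega^{n-2}\le\frac{(\mu_j-\mu(\mathcal F))^2}{\int\omega^n}.$$
Theorem A(1) now yields
$$\frac{\hat\Delta(\mathcal F)\cdot\omega^{n-2}}r\ \ge\ \sum_j\frac{\hat\Delta(\mathcal G_j^{**})\cdot\omega^{n-2}}{r_j}-\frac{\sum_jr_j(\mu_j-\mu(\mathcal F))^2}{\int\omega^n}. \tag{7.1}$$
Applied to a Jordan–Hölder filtration, (7.1) and part (1) prove (2).

For (3), use the Kähler class $\alpha_t=\alpha+t\{\omega\}$. By $\alpha$-semistability and (6.1), every subsheaf of $\mathcal F$ has $\alpha_t$-slope at most $\mu_{\alpha_t}(\mathcal F)+Ct$. So all Harder–Narasimhan slopes for $\alpha_t$ are within $O(t)$ of $\mu_{\alpha_t}(\mathcal F)$. Apply (7.1) to a refinement of that filtration with stable quotients. Since $\alpha^n>0$, we get $\hat\Delta(\mathcal F)\cdot\alpha_t^{n-2}\ge-Ct^2$. The class $\hat\Delta(\mathcal F)$ does not depend on $t$, so we may let $t\to0$. ∎

*Proof of Corollary D.* Let $\mathcal F$ be stable with the two vanishing conditions. By Lemma 2.4(b), Theorem B and (2.1), its Hermite–Einstein metric is flat. Its monodromy is a unitary representation of $\pi_1(X\setminus\Sigma)=\pi_1(X_{\rm reg})$. This representation is irreducible because $\mathcal F$ is simple. It depends only on $\mathcal F$ by Lemma 2.4(c), and it determines $\mathcal F$ by reflexivity.

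Conversely, take an irreducible unitary local system on $X_{\rm reg}$. Its Deligne extension [De] to a resolution has a reflexive direct image $\mathcal F$. The flat metric is moderate by Lemma 2.2, so $\mu(\mathcal F)=0$.

Suppose $\mathcal G\subset\mathcal F$ has rank $0<p<r$ and $\mu(\mathcal G)\ge0$. Give $\det\mathcal G$ a moderate Hermite–Einstein metric, with constant $\lambda\ge0$. For the morphism $\sigma:\det\mathcal G\to(\bigwedge^p\mathcal F)^{**}$, the function $\log|\sigma|^2$ is subharmonic and at most $C\ell_\Sigma$. By Lemma 2.4(a) it is constant. The formula $\Box|\sigma|^2=|\nabla\sigma|^2+\lambda|\sigma|^2$ then shows that $\sigma$ is parallel. This contradicts irreducibility.

So $\mathcal F$ is stable, and $\widehat{\rm ch}_2(\mathcal F)=0$ by Theorem B. ∎
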